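# Watkins's conjecture for semistable elliptic curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Watkins conjectured that the modular degree of an elliptic curve over $\mathbb Q$ of rank $r$ is divisible by $2^r$. We prove this for all semistable curves. For every curve whose mod 2 representation remains surjective over $\mathbb Q(\zeta_8)$, with no restriction on its reduction, we prove that the order of the 2-Selmer group divides the modular degree. The proof adapts the Böckle–Khare–Manning analysis of the Wiles defect to $p=2$.

## 1. Introduction

Let $E/\mathbb Q$ be an elliptic curve of conductor $N$, discriminant $\Delta_E$ and rank $r$. Its modular degree $m_E$ is the least degree of a nonconstant map $X_0(N)\to E$ over $\mathbb Q$. Watkins [Wa, Conjecture 4.1] conjectured that $2^r\mid m_E$.

**Theorem A.** *If $E$ is semistable, then $2^r\mid m_E$.*

**Theorem B.** *Let $E/\mathbb Q$ be any elliptic curve satisfying*
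$$E(\mathbb Q)[2]=0\quad\text{and}\quad \Delta_E\notin\{\pm1,\pm2\}\cdot\mathbb Q^{\times2}.\tag{H}$$
*Then $\#\mathrm{Sel}_2(E)$ divides $m_E$. In particular $2^r\mid m_E$.*

For curves with rational 2-torsion we use a separate result. Write $\omega(N)$ for the number of primes dividing $N$, and $\operatorname{ord}$ for the 2-adic valuation.

**Theorem C.** *If $E$ is semistable and $L(E,1)=0$, then $2^{\omega(N)-1}\mid m_E$.*

We do not prove the conjecture for non-semistable curves that fail (H).

### Previous results

- Calegari–Emerton [CE], Yazdani [Ya] and Kazalicki–Kohen [KK] showed that odd modular degree forces rank 0.
- For prime conductor, positive rank and root number $+1$, Kazalicki–Slijepčević [KS] recently proved $4\mid m_E$, extending [KK]. To my knowledge, no general result for prime conductor went beyond divisibility by 4.
- Atkin–Lehner involutions give $\operatorname{ord}m_E\ge\omega(N)-1-\dim E(\mathbb Q)[2]$; see Dummigan–Krishnamoorthy [DK].
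- Caro–Pasten [CP] treated semistable curves with exactly one rational point of order 2 and either no split multiplicative prime or an odd number of nonsplit ones. Families of quadratic twists with rational 2-torsion are treated in [EP] and [Ca].
- Dummigan [Du] proposed mapping $\mathrm{Sel}_2(E)$ to the tangent space of a 2-adic deformation ring. For a restricted class of curves he deduced the conjecture from a hypothetical isomorphism $R=\mathbb T$ of complete intersections. He also showed that the usual Taylor–Wiles method does not apply.

### Method

Böckle, Khare and Manning [BKM1, BKM2] showed that congruence modules and cotangent spaces can still be compared when the Hecke algebra is not a complete intersection. Freeness over the Taylor–Wiles diamond operators makes the discrepancy a sum of local terms, which come from singularities of local deformation rings.

We apply this principle to Dummigan's classes, without proving $R=\mathbb T$. The modular degree is expressed as a value of an alternating form on a cotangent space. This is a finite-level version of the congruence modules of Iyengar–Khare–Manning [IKM]. Global reciprocity makes the value divisible by 2 once for each independent Selmer class satisfying certain local conditions. Each local condition is then paid for by a local factor of 2. At infinity that factor comes from self-duality, whose use on patched modules is due to Manning [Ma].

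Some of our auxiliary primes have unipotent Frobenius modulo 2. Such primes appear in Allen's work [Al], following Skinner–Wiles. Here the powers of 2 that they introduce cancel exactly.

Throughout, $\varepsilon$ is the 2-adic cyclotomic character, and $G_v\supset I_v$ are decomposition and inertia groups.

## 2. An alternating form

Let $\Lambda$ be a commutative ring and $S=\Lambda[y_1,\dots,y_d]/(y_1^2,\dots,y_d^2)$. Let $M$ be a finite free $S$-module with a symmetric $S$-bilinear form $(\ ,\ )$, possibly degenerate. Let $A$ be a commutative $S$-algebra acting on $M$ by self-adjoint operators, and let $I\subset A$ be an ideal containing the $y_j$. Put $M_0=M/(y_1,\dots,y_d)M$.

Fix a basis of $M$ and expand the matrix of $a\in A$ as
$$a_0+\sum_j y_j\,\partial_ja+\sum_{j<k}y_jy_k\,\partial_{jk}a+\cdots.$$
For $a_1,\dots,a_d\in I$ and $x,x'\in M_0[I]$, define
$$\kappa(a_1,\dots,a_d;x,x')=\sum_{\pi\in S_d}\operatorname{sgn}(\pi)\,\big(x',\ \partial_1a_{\pi(1)}\cdots\partial_da_{\pi(d)}\,x\big)\in\Lambda .$$
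This is alternating and $\Lambda$-multilinear in the $a_i$. The formula is modelled on Lipman's residues [Li].

**Lemma 2.1.**

(a) *For $u\in A$, $\kappa(ua_1,a_2,\dots;x,x')=\kappa(a_1,a_2,\dots;ux,x')$. Hence $\kappa$ depends only on the $a_i$ modulo $I^2$.*

(b) *$\kappa(y_1,\dots,y_d;x,x')=(x',x)$.*

(c) *If $a,b,c\in I$ and $a^2+bc\in2A$, then $\kappa(b,c,a_3,\dots,a_d;x,x)\in2\Lambda$.*

*Proof.* Consider the bar complex with terms $(A/I)\otimes A^{\otimes i}\otimes(A/I)$, where tensor products are over $\Lambda$. It is a graded-commutative differential algebra under the shuffle product $*$, and $[a]$ is a cycle for $a\in I$.

A Hochschild cochain $f$ with values in $\operatorname{End}_\Lambda M_0$ defines the functional
$$u[a_1|\cdots|a_i]u'\mapsto(ux',f(a_1,\dots,a_i)u'x).$$
Cocycles kill boundaries, and coboundaries kill cycles. Each $\partial_j$ is a derivation, hence a 1-cocycle. If $F$ is the functional of $\partial_1\cup\dots\cup\partial_d$, then $\kappa=F([a_1]*\cdots*[a_d])$.

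Part (a) holds because $[a_1]u-[a_1u]$ is the boundary of $[a_1|u]$. Part (b) holds because $\partial_jy_k=\delta_{jk}$.

For (c), reduce modulo 2 and take $x'=x$. Reversal of tensors, $\zeta\mapsto\zeta^\circ$, is then an automorphism of the differential algebra. We claim that $F(\zeta)=F(\zeta^\circ)$ for every cycle $\zeta$.

Let $\theta$ be the Gram matrix. The identity $\theta a=a^t\theta$ shows that $\theta_0$ is $A$-linear and that $\theta_0\partial_j-\partial_j^t\theta_0$ is a coboundary. Moving $\theta_0$ through the cup product, we see that $F$ agrees on cycles with
$$[a_1|\cdots|a_d]\mapsto x^t(\partial_1a_1)^t\cdots(\partial_da_d)^t\theta_0x=(x,\partial_da_d\cdots\partial_1a_1x).$$
This is the functional of $\partial_d\cup\dots\cup\partial_1$ evaluated on the reversed chain. Since $\partial_j\cup\partial_k+\partial_k\cup\partial_j$ is the coboundary of $\partial_{jk}$, the claim follows.

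Now $\zeta=([a|a]+[b|c])*[a_3]*\cdots*[a_d]$ is a cycle, and $\zeta+\zeta^\circ=[b]*[c]*[a_3]*\cdots*[a_d]$. This proves (c). ∎

## 3. The main inequality and the auxiliary primes

In §§3–5, $E$ satisfies (H), and $\phi:X_0(N)\to E$ has degree $m$. Let $\rho$ be the representation on $T=T_2E$. Put
$$V=E[2],\qquad \operatorname{ad}=\operatorname{End}T,\qquad \mathfrak g=\operatorname{ad}/2,\qquad K=\mathbb Q(\sqrt{\Delta_E}),$$
and let $\operatorname{ad}^0\subset\operatorname{ad}$ be the trace-zero part. The image of $\bar\rho$ is $\mathrm{GL}_2(\mathbb F_2)=S_3$.

Embed $V$ in $\mathfrak g$ by sending a nonzero vector to the transvection fixing it. The trace form restricts to the Weil pairing on $V$, and there is an orthogonal decomposition
$$\mathfrak g=V\oplus\mathbb F_4,\qquad \mathbb F_4\cong\operatorname{Ind}_K^{\mathbb Q}\mathbb F_2 .$$
Here $\mathbb F_4$ is spanned by the elements of order 3. All local pairings use the trace form.

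### Local conditions

Fix an odd prime $p_0$ at which $\Delta_E$ has odd valuation. Let $P$ be the set of primes $p\ne p_0$ dividing $2N$, and put $\Sigma=P\cup\{p_0,\infty\}$. Define saturated lattices of cocycles $Z_v\subset Z^1(G_v,\operatorname{ad})$ as follows.

| $v$ | $Z_v$ | rank |
|---|---|---|
| $p_0$ | $Z^1(G_v,\operatorname{ad})$ | 4 |
| odd $p\in P$ | $Z^1(G_v,\operatorname{ad}^0)$ | 3 |
| $2$ | cocycles in $\operatorname{ad}^0$ with class in $H^1_g$ | 4 |
| $\infty$ | $Z^1(G_v,\operatorname{ad}^0)$ | 2 |

At finite places the ranks follow from the Euler characteristic formula and [BK, §3], because the Weil–Deligne representation of $E$ has no nonzero map to its Tate twist. For the same reason $H^1_g=H^1_f$ over every finite extension of $\mathbb Q_2$.

Let $L_v\subset H^1(G_v,\mathfrak g)$ be the image of $Z_v$. Since $Z_v$ is saturated and contains all coboundaries,
$$\dim L_v-\dim H^0(G_v,\mathfrak g)=\operatorname{rank}Z_v-4.\tag{1}$$
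Let $\mathcal S$ be the group of classes in $H^1(\mathbb Q,V)$ that are unramified outside $\Sigma$ and orthogonal to $L_v$ for all $v\in\Sigma$.

Call $E$ *ordinary* if it has good ordinary or multiplicative reduction at 2. Fix a basis $e_1,e_2$ of $T$. In the ordinary case choose it so that $I_2$ acts on $e_1$ by $\varepsilon$, and fix $g_0\in I_2$ with $\varepsilon(g_0)=-1$. For a cocycle $z$, define the following coordinates.

- If $E$ is ordinary, $t(z)$ is the lower left entry of $z(g_0)$.
- If $\Delta_E>0$, complex conjugation $\iota$ is diagonalizable on $T$. Then $b(z)$ and $c(z)$ are the off-diagonal entries of $z(\iota)$ in an eigenbasis.

Put $\gamma_\infty=1$ if $\Delta_E>0$. Put $\gamma_2=1$ if $E$ is ordinary and $t(Z_2)\not\subset2\mathbb Z_2$. Otherwise these numbers are 0.

Let $\nu_p$ be the exponent of $p$ in $N$. Put $\beta_p=1$ for odd $p\in P$. Put $\beta_{p_0}=1$ if $\nu_{p_0}=2$, and $\beta_{p_0}=0$ otherwise. Put $\beta_2=0,1,1,3$ according as $\nu_2=0,1,2$ or $\nu_2\ge3$.

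**Theorem 3.1.** $\ \operatorname{ord}m\ \ge\ \dim\mathcal S+\gamma_\infty+\gamma_2+\sum_p\beta_p$.

### Auxiliary primes

Let $F=\mathbb Q(\mu_{2^\infty},\,p^{1/2^\infty}:p\in P)$. It is a pro-2 extension unramified at $p_0$, so it is linearly disjoint from $\mathbb Q(E[2])$.

**Lemma 3.2.** *There are $g_1,\dots,g_d\in G_F$, with $\bar\rho(g_j)\ne1$ and $\operatorname{tr}\rho(g_j)\ne\pm2$, such that the kernel of*
$$H^1(G_{\mathbb Q,\Sigma},\mathfrak g)\to\bigoplus_j\mathfrak g/(g_j-1)\mathfrak g,\qquad \xi\mapsto(\xi(g_j))_j,$$
*lies in $H^1(G_{\mathbb Q,\Sigma},\mathbb F_4)$ and has dimension at most $|P|+1$.*

*Proof.* The group is finite and the map respects the decomposition of $\mathfrak g$, so we may treat one class at a time.

Let $\xi\ne0$ take values in $V$. The group $\operatorname{Gal}(F(E[2])/\mathbb Q)$ has a normal subgroup of order 3 with no invariants in $V$, so its $H^1$ with values in $V$ vanishes. Hence $\xi$ maps $G_{F(E[2])}$ onto $V$. There is therefore a nonempty open set of $g\in G_F$ with $\bar\rho(g)$ of order 2 and $\xi(g)\notin(g-1)V$.

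If such a $g$ has trace $\pm2$, then $\pm\rho(g)$ is a nontrivial unipotent, so $E$ has no complex multiplication. By Serre's open image theorem $\rho(G_F)$ is then open in $\mathrm{SL}_2(\mathbb Z_2)$, and we can perturb $g$.

A class with values in $\mathbb F_4$ is a quadratic character of $G_K$. If it is nontrivial on $G_{KF}$, it is detected by some $g\in G_{KF}$ with $\bar\rho(g)$ of order 3. Such a $g$ has odd trace. The remaining characters factor through $\operatorname{Gal}(KF/K)=\operatorname{Gal}(F/\mathbb Q)$, so they come from the subgroup of $\mathbb Q^\times/\mathbb Q^{\times2}$ generated by $-1$ and $P$. ∎

For $v\in\Sigma$, let $R_v$ be the framed lifting ring of $\bar\rho|_{G_v}$, with determinant $\varepsilon$ if $v\ne p_0$. At 2 we pass to a quotient. Fix a finite extension of $\mathbb Q_2$ over which all weight 2 newforms of 2-adic conductor exponent at most $\nu_2$ become semistable. Take Kisin's quotient [Ki2] for lifts that are semistable over this field with Hodge–Tate weights in $\{0,1\}$.

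Let $\Omega_v$ be the cotangent module of $R_v$ at $\rho$. Every homomorphism $\Omega_v\to\mathbb Z_2$ gives a cocycle in $Z_v$. Choose $k$ so that $2^k$ kills the torsion of every $\Omega_v$ and
$$k\ge k_0:=\operatorname{ord}\prod_j\big((\operatorname{tr}\rho(g_j))^2-4\big).$$
Fix $n>k+\operatorname{ord}m$, and put $\Lambda=\mathbb Z/2^n$.

By Chebotarev's theorem, choose distinct primes $q_j\notin\Sigma$ with Frobenius elements $\mathrm{Fr}_j$ that agree with $g_j$ on $E[2^n]$, on $\mu_{2^{n+1}}$, on $p^{1/2^n}$ for $p\in P$, and on all cocycles $G_{\mathbb Q,\Sigma}\to\mathfrak g$. Write $Q$ for the set of the $q_j$, and also for their product. Put
$$a_j=a_{q_j}(E),\qquad\Phi_j=\rho(\mathrm{Fr}_j),\qquad D=(\mathbb Z/Q)^\times\otimes\Lambda\cong\Lambda^d .$$
The images of $-1$ and of all $p\in P$ in $D$ are trivial.

Let $\sigma_j$ generate tame inertia at $q_j$. Since $\Phi_j$ is nonscalar modulo 2, there is a linear form $\mu_j$ on $\operatorname{ad}$ with $\mu_j(1)=0$ and $\mu_j(\Phi_j)=-1$. Put $s_j(z)=\mu_j(z(\sigma_j))$. Suppose $z$ takes values in $\operatorname{ad}\otimes W$ for a $\Lambda$-module $W$. The tame relation shows that $z(\sigma_j)$ commutes with $\Phi_j$, so
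$$z(\sigma_j)=u-s_j(z)\Phi_j\quad\text{for some scalar }u\in W.\tag{2}$$

## 4. The Hecke module

### The curve and its automorphisms

Let $X_Q$ be the modular curve of level $\Gamma_0(N)$ at $N$ and of level $\Gamma_H(Q)$ at $Q$, where $H=\ker((\mathbb Z/Q)^\times\to D)$. We use the models and Hecke conventions of [DDT].

Let $\mathbb T$ be the $\mathbb Z_2$-algebra generated by $D$ and the $T_\ell$ for $\ell\nmid2NQ$, localized at $\bar\rho$. Let $H_Q$ be the corresponding localization of $H_1(X_Q,\mathbb Z_2)=T_2\operatorname{Jac}X_Q$. The algebra $\mathbb T$ is reduced and $\mathbb Z_2$-flat. Let $\mathfrak p$ be the kernel of the augmentation $\mathbb T\to\mathbb Z_2$ given by $E$.

By Carayol [Car], $\rho$ lifts to $\rho_Q:G_{\mathbb Q}\to\mathrm{GL}_2(\mathbb T)$, and $\mathbb T[G_{\mathbb Q}]$ acts on $H_Q$ through its quotient $M_2(\mathbb T)$. For each $v\in\Sigma$ we get a map $R_v\to\mathbb T$. The elements $\delta_j=\det\rho_Q(\sigma_j)$ form a basis of $D$.

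View $X_Q$ adelically. For $p\in P$, the centre $\mathbb Q_p^\times$ acts trivially, because $p$ is trivial in $D$. Put
$$w_p=\begin{pmatrix}0&1\\p^{\nu_p}&0\end{pmatrix},\qquad u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix}.$$
For $p\in P$, let $B_p$ be the group generated modulo $\mathbb Q_p^\times K_0(p^{\nu_p})$ by the following elements of its normalizer:

- $w_p$, if $p$ is odd or $\nu_p=1$;
- $u(1/2)$, if $p=2$ and $\nu_2=2$;
- $u(1/2)$ and $w_2$, if $p=2$ and $\nu_2\ge3$.

In the last case $u(1/2)$ commutes with its $w_2$-conjugate modulo $K_0(2^{\nu_2})$, so $B_2$ is dihedral of order 8. If $\nu_{p_0}=2$, let $B_{p_0}$ be generated by the involution $p_0^{-1}w_{p_0}$. All other $B_p$ are trivial.

Thus $|B_p|=2^{\beta_p}$. The group $B=\prod B_p$ acts over $\mathbb Q$ on $X_Q$ and $X_0(N)$. It commutes with $\mathbb T$ and with the operators $U_j=U_{q_j}$. By uniqueness of the newvector, it acts on $\phi^*T$ through a character $\chi:B\to\{\pm1\}$.

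If $\nu_2\le1$, the Jacobian is semistable at 2. Let $H_Q'\subset H_Q$ then be the part coming from the maximal multiplicative 2-divisible subgroup of its Néron model. This construction is functorial, and $I_2$ acts on $H_Q'$ by $\varepsilon$.

**Lemma 4.1.** *The module $H_Q$ is free over $\mathbb Z_2[D\times B]$. If $\nu_2\le1$, so is $H_Q'$.*

*Proof.* Put $\mathcal G=D\times B$. Choose a prime $\ell\nmid NQ$ with $\ell\equiv7\pmod 8$, with every $p\in P$ a square modulo $\ell$, and with $a_\ell(E)$ odd. Let $Y\subset X$ be the open and complete curves obtained by adding $\Gamma_0(\ell)$-structure. The operator $T_\ell$ is invertible on $H_Q$ and factors equivariantly through $\operatorname{Jac}X$. So it suffices to treat $X$.

We first show that $\mathcal G$ acts freely on the geometric points of $Y$ in characteristic 0, and also in characteristic 2 if $\nu_2\le1$. An element fixing a point is induced by a self-quasi-isogeny $\alpha$ of the underlying elliptic curve. It has finite order modulo scalars, its degree is a unit outside $P$, and it preserves the subgroup of order $\ell$. Scalars with these properties induce the identity of $\mathcal G$.

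A nontrivial stabilizer would therefore give a nonscalar such $\alpha$ with scalar square, so that $\alpha^2=-\deg\alpha$. Then $-\deg\alpha$ would be a square modulo $\ell$, contrary to the choice of $\ell$.

It follows that $R\Gamma_c(Y(\mathbb C),\mathbb Z_2)$ is a perfect complex of $\mathbb Z_2[\mathcal G]$-modules. Choose a prime $\ell'\equiv1\pmod{2NQ\ell}$ with $a_{\ell'}(E)$ odd. The operator $T_{\ell'}$ acts by the even number $1+\ell'$ on $H^2_c(Y)$ and on $\ker(H^1_c(Y)\to H^1(X))$.

The idempotent $\lim_i T_{\ell'}^{i!}$ thus cuts out a perfect complex whose only cohomology is a summand of $H^1(X)$. This module is $\mathbb Z_2$-free and has finite projective dimension over the local ring $\mathbb Z_2[\mathcal G]$, so it is free. The localization at $\bar\rho$ is a summand of it.

Now let $\nu_2\le1$, and let $Y_s\subset X_s$ be the geometric special fibres at 2. The curve $X_s$ is semistable and the cusps are disjoint smooth sections [DR]. The multiplicative part of the Tate module is $H^1(X_s,\mathbb Z_2)(1)$. The preimage of $H^1(X_s,\mathbb Z_2)$ in $H^1_c(Y,\mathbb Z_2)$ is $H^1_c(Y_s,\mathbb Z_2)$, which is therefore Hecke-stable.

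The complex $R\Gamma_c(Y_s,\mathbb Z_2)$ is again perfect. By Artin–Schreier theory its cohomology lies in degree 1, also modulo 2. Hence $H^1_c(Y_s,\mathbb Z_2)$ is free over $\mathbb Z_2[\mathcal G]$. Localizing removes the cusps and proves the claim. ∎

Let $\mathcal H$ and $\mathcal H'$ be the $\chi$-eigenspaces in $H_Q$ and $H_Q'$. They are free over $\mathbb Z_2[D]$, so the norm identifies their $D$-coinvariants with their $D$-invariants. Pullback along $X_Q\to X_0(N)\to E$ thus gives an $M_2(\mathbb T)$-linear map $i:T\to\mathcal H_D$. If $E$ is ordinary, then $i(e_1)\in\mathcal H'_D$.

### The pairing

Let $w$ be the Atkin–Lehner involution of $X_Q(\mathbb C)$ at $Q$. Adelically it is $g\mapsto g/\det g$ followed by right translation by $\left(\begin{smallmatrix}0&1\\q_j&0\end{smallmatrix}\right)$ at each $q_j$. It commutes with $B$, since the determinants of the generators of $B$ act trivially.

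Write $x\cdot y$ for the intersection pairing. The operators in $\mathbb T$ and the $U_j$ are self-adjoint for the alternating pairing $x\cdot wy$.

The adjoint of $g\in M_2(\mathbb T)$ is $\operatorname{tr}g-g$. For the full Fricke involution in place of $w$, this holds because rational homology is free of rank two over the full Hecke algebra, which acts self-adjointly [DDT, Chapter 1]. The two involutions differ by an automorphism that is defined over $\mathbb Q$ and commutes with $\mathbb T$, so it holds for $w$.

By Lemma 4.1, $\mathcal H=(\sum_{g\in B}\chi(g)g)H_Q$. Hence
$$[x,y]=\frac1{|B|}\sum_{\delta\in D}(x\cdot w\delta y)\,\delta^{-1}$$
takes values in $\mathbb Z_2[D]$ on $\mathcal H$. It is skew-symmetric and $\mathbb Z_2[D]$-bilinear, with the same adjoints. If the norms of $x,y$ are the pullbacks of $x_0,y_0\in H_1(X_0(NQ))$, then the augmentation of $[x,y]$ is $(x_0\cdot wy_0)/|B|$.

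Let $e_{ab}\in M_2(\mathbb T)$ be the matrix units. The module $M=e_{11}\mathcal H$ is free over $\mathbb Z_2[D]$, and $(x,y)=[x,e_{21}y]$ is a symmetric form on it.

Put $\Omega=(\mathfrak p/\mathfrak p^2)\otimes\Lambda$. The map $\mathbf z(g)=\rho_Q(g)\rho(g)^{-1}-1$ is a cocycle with values in $\operatorname{ad}\otimes\Omega$. Write $s_j,b,c,t\in\Omega$ for its coordinates, when these are defined.

**Proposition 4.2.** *For every choice of the lift $\rho_Q$, there is an alternating $d$-linear form $\kappa:\Omega^d\to\Lambda$ such that:*

(i) *$\operatorname{ord}\kappa(s_1,\dots,s_d)=\operatorname{ord}(m/|B|)$;*

(ii) *if $\Delta_E>0$, then $\kappa(b,c,\dots)\in2\Lambda$;*

(iii) *if $E$ is ordinary, then $\kappa(t,\dots)\in2\Lambda$;*

(iv) *if both hold, then $\kappa(b,c,t,\dots)\in4\Lambda$.*

*In (ii)–(iv) the dots denote arbitrary arguments.*

*Proof.* Base change along $\mathbb Z_2[D]\to S$, $\delta_j\mapsto1+y_j$. Apply §2 to $M$, with $A$ generated by $\mathbb T$ and the $U_j$, with $I=\mathfrak pA$, and with $x=x'=i(e_1)$.

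(i) Put $\mathsf F=\rho_Q(\mathrm{Fr}_j)$ and $\mathsf N=\rho_Q(\sigma_j)-1$. Then
$$(\operatorname{tr}\mathsf F-\mathsf F-U_j)\,\mathsf N=0.\tag{3}$$
It suffices to check this for each newform. If its level is prime to $q_j$, then $\mathsf N=0$. Otherwise its representation has an unramified quotient on which Frobenius acts by $U_j$ [DDT, Theorem 3.1]. The image of $\mathsf N$ lies in the kernel of that quotient, where $\operatorname{tr}\mathsf F-\mathsf F$ acts by $U_j$.

Modulo $I^2$ we have $\mathsf N=u-s_j\Phi_j$ by (2). The coefficient of $\Phi_j$ in (3) gives $u=U_js_j$. Therefore
$$y_j\equiv\operatorname{tr}\mathsf N\equiv(2U_j-a_j)s_j\pmod{I^2}.$$
With $\Theta=\prod_j(2U_j-a_j)$, Lemma 2.1(a),(b) give
$$(x,\Theta x)=\kappa(s_1,\dots,s_d;\Theta^2x,x).$$

Let $x_1,x_2\in H_1(X_0(NQ))$ be the pullbacks of $e_1,e_2$. On them, $U_j$ acts as $q_jw_{q_j}$ and $U_j^2-a_jU_j+q_j$ vanishes. For $J\subset\{1,\dots,d\}$, the projection formula gives
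$$\Big(\prod_{j\in J}w_{q_j}\Big)x_1\cdot wx_2=m\,(e_1\cdot e_2)\prod_{j\in J}(q_j+1)\prod_{j\notin J}a_j .$$
Consequently
$$\prod_j(a_j^2-4q_j)\cdot\kappa(s_1,\dots,s_d)\equiv(e_1\cdot e_2)\frac m{|B|}\prod_j\big(2q_j(q_j+1)-a_j^2\big)\pmod{2^n}.$$
Both products have valuation $k_0$, the number $e_1\cdot e_2$ is a unit, and $n>k_0+\operatorname{ord}m$. This proves (i).

(ii) In an eigenbasis for $\rho(\iota)$ we have
$$\rho_Q(\iota)=\begin{pmatrix}1+a&\tilde b\\ \tilde c&-1-a\end{pmatrix},\qquad a^2+2a+\tilde b\tilde c=0.$$
Here $a,\tilde b,\tilde c\in\mathfrak p$, and $\tilde b,\tilde c$ lift $b,c$ up to sign. Apply Lemma 2.1(c).

(iii), (iv) Define $f_1,f_2:\mathcal H'\to M$ by $f_1h=e_{11}h$ and $f_2h=e_{12}h$. The element $g_0$ acts by $-1$ on $\mathcal H'$ and has determinant $-1$. Hence $\mathcal H'$ is isotropic, which means
$$(f_1h,f_2h')=(f_2h,f_1h').\tag{4}$$
Let $(\tilde t,t')$ be the bottom row of $\rho_Q(g_0)$. Then $\tilde t$ lifts $-t$, and $t'\equiv1\pmod{\mathfrak p}$. The equation $(g_0+1)\mathcal H'=0$ gives
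$$\tilde tf_1+(1+t')f_2=0.\tag{5}$$

Consider the free $\mathbb Z_2[D]$-module
$$\widetilde M=\mathcal H'\oplus M\oplus\operatorname{Hom}_{\mathbb Z_2[D]}(\mathcal H',\mathbb Z_2[D]).$$
Give it the symmetric form that is the given one on $M$ and evaluation between the outer summands. For $a=1,2$, define
$$F_a(h,y,\eta)=\big(0,\ f_ah,\ (y,f_a\,\cdot\,)\big).$$
These operators are $\mathbb T$-linear and self-adjoint. They commute by (4), and they satisfy the relation (5).

Apply §2 to $\widetilde M\otimes S$, with the algebra generated by $\mathbb T,F_1,F_2$ and the ideal $(\mathfrak p,F_2)$. Let $h$ be $i(e_1)$, regarded in the first summand. It is killed by this ideal, and $F_1h=x$. Lemma 2.1(a) gives
$$\kappa(\tilde t,\dots;x,x)=\kappa(\tilde tF_1,\dots;h,F_1h)=-2\,\kappa(F_2,\dots;h,F_1h).$$
This proves (iii).

The last $\kappa$ is the form of §2 for the symmetric pairing $(F_1\,\cdot\,,\cdot\,)$, evaluated at the pair $(h,h)$. By Lemma 2.1(c) it is even when $\tilde b,\tilde c$ are among its arguments. This proves (iv). ∎

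## 5. Proof of Theorem 3.1

Put $\Lambda'=\mathbb Z/2^{n-k}$ and $\Omega'=\Omega/\Omega[2^k]$. The form $\kappa$ induces a $\Lambda'$-valued form on $\Omega'$, and $\kappa(s_1,\dots,s_d)$ remains nonzero. Write $(-)^*=\operatorname{Hom}(-,\Lambda')$.

**Step 1: passage to cocycles.** Let $Z$ be the finite module of cocycles $G_{\mathbb Q,\Sigma\cup Q}\to\operatorname{ad}\otimes\Lambda'$ whose restriction to $G_v$ lies in $Z_v\otimes\Lambda'$ for all $v\in\Sigma$. The map $\Omega_v\to\Omega'$ kills torsion. So the restriction to $\Omega_v$ of an element of $\Omega'^*$ lifts to $\mathbb Z_2$. Composition with $\mathbf z$ therefore defines a map $\Omega'^*\to Z$.

The module $Z$ contains the coboundaries $Z_{\rm cob}\cong\Lambda'^3$ and the scalar cocycles $Z_{\rm sc}=\operatorname{Hom}(D,\Lambda')\cong\Lambda'^d$. Their sum is direct and free. Since $\Lambda'$ is self-injective, we can write
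$$Z=Z_{\rm cob}\oplus Z_{\rm sc}\oplus Z^0 .$$

Conjugating $\rho_Q$ by elements of $1+M_2(\mathfrak p)$ changes the map $\Omega'^*\to Z$ by an arbitrary map to $Z_{\rm cob}$. So choose $\rho_Q$ such that the image lies in $Z_{\rm sc}\oplus Z^0$. Projecting to $Z^0$ and dualizing gives a map
$$\Omega^0:=(Z^0)^*\to\Omega'.$$
The coordinates $s_j,b,c,t$ vanish on $Z_{\rm sc}$. Regarded as elements of $\Omega^0$, they therefore map to the elements of $\Omega'$ with the same names. Pull $\kappa$ back to $\Omega^0$.

**Step 2: every value of $\kappa$ on $\Omega^0$ is divisible by $2^{\gamma_\infty+\gamma_2}$.** Call $b,c$ *special* if $\gamma_\infty=1$, and call $t$ special if $\gamma_2=1$. There are $e=2\gamma_\infty+\gamma_2$ special coordinates. Modulo 2 they vanish on coboundaries, and they impose $e$ independent conditions on $L_\infty\oplus L_2$.

Consider the Selmer group of $\mathfrak g$ with conditions $L_v$ cut down by the special coordinates, and with no condition at $Q$. Its dual Selmer group has dimension at most $|P|+1$ by Lemma 3.2. The terms (1) sum to $-(|P|+1)$. Each $q_j$ contributes $\dim H^2(G_{q_j},\mathfrak g)=2$. The Greenberg–Wiles formula [DDT, §2.3] thus bounds the dimension of this Selmer group by $2d-e$.

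By saturation of the $Z_v$, elements of $Z[2]$ are $\mathfrak g$-valued cocycles with local classes in the $L_v$. The scalar cocycles account for $d$ dimensions of our Selmer group. Hence the subspace of $Z^0[2]$ killed by the special coordinates has dimension at most $d-e$.

Dually, $\Omega^0$ is generated by the special coordinates and $d-e$ further elements. Every value of $\kappa$ is a multiple of its value on these $d$ generators. Proposition 4.2(ii)–(iv) completes this step.

**Step 3: reciprocity.** For $\xi\in\mathcal S$ put $\xi_j=\operatorname{tr}(\Phi_j\xi(\mathrm{Fr}_j))\in\mathbb F_2$. The space $\mathfrak g/(\mathrm{Fr}_j-1)\mathfrak g$ is dual to the span of $1$ and $\Phi_j$, and $\xi$ has trace zero. So $\xi\mapsto(\xi_j)_j$ is injective by Lemma 3.2.

For $z\in Z^0[2]$, the local pairings of $z$ and $\xi$ vanish outside $Q$. By global reciprocity and (2),
$$0=\sum_j\operatorname{tr}\big(z(\sigma_j)\xi(\mathrm{Fr}_j)\big)=\sum_j\xi_js_j(z).$$
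Thus $\sum_j\xi_js_j$ vanishes in $\Omega^0/2$. After a change of variables in $\mathrm{GL}_d(\mathbb Z)$, at least $\dim\mathcal S$ of the $s_j$ lie in $2\Omega^0$.

By Step 2, $\kappa(s_1,\dots,s_d)$ is divisible by $2^{\dim\mathcal S+\gamma_\infty+\gamma_2}$. Proposition 4.2(i) now gives the theorem. ∎

## 6. Proof of Theorem B

Let $E$ satisfy (H), and put $h_p=\dim E(\mathbb Q_p)[2]$. Let $\mathcal T$ be the set of odd primes $p$ at which $E$ is additive but its twist by $p^*=(-1)^{(p-1)/2}p$ is semistable. Let $E_0$ be the twist of $E$ by $\prod_{p\in\mathcal T}p^*$. It satisfies (H), and it has the same modules $V$ and $\operatorname{ad}$ as $E$.

**Lemma 6.1.** $\ \operatorname{ord}m_E\ge\operatorname{ord}m_{E_0}+\sum_{p\in\mathcal T}h_p$.

*Proof.* Up to Manin constants this follows from the twisting formula in [Wa]. We avoid those constants by Ihara's argument. All cyclic isogenies from these curves have odd degree, so we may work with optimal curves. We treat one prime at a time.

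Let $f_0$ have level $N_0$ with $p^2\nmid N_0$, and let $f=f_0\otimes\psi$, where $\psi$ is quadratic of conductor $p$. By the Rankin–Selberg formula, the ratio $\|f\|^2/\|f_0\|^2$ of unnormalized Petersson norms is
$$\frac{(p-1)\big((p+1)^2-a_p(f_0)^2\big)}p\ \text{ if }p\nmid N_0,\qquad\frac{p^2-1}p\ \text{ if }p\mid N_0.$$
In both cases its valuation is at least $h_p$. The modular degree is $4\pi^2\|f\|^2$ divided by the covolume of the period lattice.

Let $\mathcal L(f)$ be the $\mathbb Z_{(2)}$-span of the modular symbols of $f$. For every modulus there are primes $\ell\equiv1$ with $a_\ell$ odd. By the Manin–Drinfeld argument, $\mathcal L(f)$ is therefore the localized period lattice, and likewise for $f_0$. It suffices to show that $\tau\mathcal L(f)=\mathcal L(f_0)$, where $\tau$ is the Gauss sum of $\psi$. With sums over $a$ modulo $p$,
$$\tau f=\sum_a\psi(a)f_0|u(a/p),\qquad \tau\sum_a\psi(a)f|u(a/p)=\pm\Big(pf_0-\sum_af_0|u(a/p)\Big).$$

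The first identity gives $\tau\mathcal L(f)\subset\mathcal L(f_0)$. If the inclusion is proper, a nonzero map from the quotient to $\mathbb F_2$ gives a nonzero $\mathbb F_2$-valued modular symbol $\varphi$ with the eigenvalues of $f_0$. By the second identity $\varphi$ is invariant under $u(1/p)$. It is also invariant under $\Gamma_0(N_0)$, and under the Atkin–Lehner involution at $p$ if $p\mid N_0$.

Let $N'$ be the prime-to-$p$ part of $N_0$. The group $\Gamma_0(N'p)$ and $u(1/p)$ generate the conjugate of $\Gamma_0(N')$ by $\operatorname{diag}(p^{-1},1)$. So $\varphi$ is invariant under both that conjugate and $\Gamma_0(N')$. These generate the group $\Gamma_0(N')$ of $\mathrm{SL}_2(\mathbb Z[1/p])$.

By the congruence subgroup property [Se], the homomorphism $g\mapsto\varphi(\infty,g\infty)$ vanishes on a congruence subgroup. Thus $\varphi$ is a boundary symbol at some level, and $T_\ell\varphi=(1+\ell)\varphi=0$ for odd primes $\ell\equiv1$ modulo that level. This is a contradiction when $a_\ell$ is odd. ∎

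From now on $\Sigma,Z_v,L_v,\mathcal S,\beta_p,\gamma_v$ refer to $E_0$. Let $\mathcal K_v\subset H^1(G_v,V)$ be the Kummer image for $E$. It is its own annihilator. Its dimension is $h_p$ at odd $p$, $1+h_2$ at 2, and $\gamma_\infty$ at infinity. Let $\epsilon_v$ be the rank of the pairing $L_v\times\mathcal K_v\to\mathbb F_2$.

**Lemma 6.2.** *We have $\epsilon_\infty\le\gamma_\infty$ and $\epsilon_2\le\beta_2+\gamma_2$. For odd $p\in\Sigma\setminus\mathcal T$ we have $\epsilon_p\le\beta_p$.*

*Proof.* The bound at infinity is immediate. At the other places in question, $E$ is an unramified twist of $E_0$.

*Odd $p$, multiplicative reduction.* Use a basis whose first vector $e_1$ spans the toric line. The identity component $E^0(\mathbb Q_p)$ gives classes $\alpha e_1$ with $\alpha\in H^1(G_p,\mathbb F_2)$ unramified. The pairing of such a class with $z\in Z_p$ is $(z_{21}+\operatorname{tr}z)\cup\alpha$.

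The cocycles $z_{21}$ and $\operatorname{tr}z$ take values in $\mathbb Z_2(-1)$ and $\mathbb Z_2$, so they vanish on inertia. The pairing is therefore zero. The group $E(\mathbb Q_p)/E^0(\mathbb Q_p)$ is cyclic, and has odd order if $p=p_0$. Hence $\epsilon_p\le\beta_p$.

*Odd $p$, additive reduction.* We may assume $h_p>0$. Since $p\notin\mathcal T$, inertia acts on $T$ through a finite 2-group of order greater than 2. This group is tame, so it is cyclic of order 4, and it acts nontrivially on $V$. Hence $\nu_p=2$ and $\epsilon_p\le h_p=1=\beta_p$.

*$p=2$, ordinary reduction.* For $z\in Z_2$, the entry $z_{21}$ is a de Rham cocycle for an unramified twist $\eta$ of $\varepsilon^{-1}$. Since $H^1_g(G_2,\mathbb Q_2(\eta))=0$, we have $z_{21}=x(\eta-1)$ with $x=-t(z)/2$.

Suppose that $t(z)$ is even; this imposes $\gamma_2$ conditions on $L_2$. Subtracting an integral coboundary makes $z$ upper triangular. Its $V$-component is then $\bar z_{12}e_1$, with $\bar z_{12}\in H^1(G_2,\mu_2)=\mathbb Q_2^\times/\mathbb Q_2^{\times2}$.

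The classes of units map into $\mathcal K_2$. Indeed $\mu_2$ embeds in the identity component $\mathcal E^0$ of the Néron model, and $H^1_{\rm fl}(\mathbb Z_2,\mathcal E^0)=0$. Units have index 2, so $\epsilon_2\le\gamma_2+1$. This settles multiplicative reduction.

For good reduction, the first-order deformation given by $z$ is crystalline. Then $z_{11}$ is unramified, and $z_{12}|_{I_2}\in H^1(I_2,\mathbb Z_2(1))$ is the class of a unit. Hence $\epsilon_2\le\gamma_2$.

For the next two cases we use the following fact. Suppose $E$ has good reduction over an extension $K'/\mathbb Q_2$ of ramification index $e'$. The deformation given by $z\in Z_2$ is crystalline over $K'$, so it comes from a 2-divisible group [Ki1]. By Fontaine's bound [Fo], the upper ramification groups $G_{K'}^u$ with $u>2e'-1$ act trivially on finite flat group schemes killed by 2. So every class in $L_2$ vanishes on these groups. Put $\pi=2^{1/3}$.

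*$p=2$, good supersingular reduction.* Here $h_2=0$, and $H^1(G_2,V)$ is the two-dimensional kernel of the norm on the square classes of $\mathbb Q_2(\pi)$. Consider the subspace of classes vanishing on $G_2^u$ for all $u>1$. It contains the $V$-component of $L_2$. It also contains the line $\mathcal K_2$, whose classes are finite flat.

It is a proper subspace: $3(1+\pi)$ has norm $81$, and its square root has ramification break $5$ over $\mathbb Q_2(\pi)$, hence $5/3$ over $\mathbb Q_2$. So the subspace equals $\mathcal K_2$, and $\epsilon_2=0$.

*$p=2$, $\nu_2=2$.* The reduction is additive and tame, so it becomes good over $\mathbb Q_2(\pi)$. Restricting to this odd-degree extension shows that $H^1_{\rm ur}(G_2,V)\subset\mathcal K_2$.

By Fontaine's bound, the classes in $L_2$ vanish on $G_2^2=G_{\mathbb Q_2(\pi)}^6$. Their images in $H^1(G_2,V_{I_2})$ are therefore given on inertia by square roots of units. Such classes annihilate $H^1_{\rm ur}(G_2,V^{I_2})$. So $L_2$ is orthogonal to an $h_2$-dimensional subspace of $\mathcal K_2$, and $\epsilon_2\le1=\beta_2$.

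*$p=2$, $\nu_2\ge3$.* Here $\epsilon_2\le1+h_2\le3=\beta_2$. ∎

A class in $\mathrm{Sel}_2(E)$ lies in $\mathcal S$ if it is trivial at each $p\in\mathcal T$ and orthogonal to $L_v$ at each $v\in\Sigma\setminus\mathcal T$. By Lemma 6.2, Theorem 3.1 and Lemma 6.1,
$$\begin{aligned}\dim\mathrm{Sel}_2(E)&\le\dim\mathcal S+\gamma_\infty+\gamma_2+\sum_p\beta_p+\sum_{p\in\mathcal T}h_p\\&\le\operatorname{ord}m_{E_0}+\sum_{p\in\mathcal T}h_p\ \le\ \operatorname{ord}m_E.\end{aligned}$$
This proves Theorem B. ∎

## 7. Proofs of Theorems C and A

### Proof of Theorem C

Put $\omega=\omega(N)$, and let $W=\{w_a:a\mid N\}$ be the Atkin–Lehner group. Take $\phi:X_0(N)\to E$ of degree $m_E$ with $\phi(\infty)=0$. Then
$$\phi\circ w_a=\eta_a\phi+t_a,\qquad\eta_a=\pm1,\quad t_a=\phi(w_a\infty)\in E(\mathbb Q)_{\rm tors}.$$
Since $L(E,1)=0$, we have $t_N=0$.

Composing $\phi$ with multiplication by an odd integer, we may assume that the group $C$ generated by the $t_a$ is a 2-group. If $C=0$, then $\phi$ factors through the quotient by a subgroup of index at most 2 in $W$, and we are done.

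**Even $N$.** For odd $a$, the divisor $(w_a\infty)+2(w_{2a}\infty)$ is the pullback of a cusp of $X_0(N/2)$. Since $E$ is new, $t_a+2t_{2a}=2t_2$. Also $t_{2a}=\eta_2t_a+t_2$. Hence $(1+2\eta_2)t_a=0$, so $t_a=0$. Then $t_{2a}=t_2=t_N=0$, and $C=0$.

**Odd $N$.** Assume $C\ne0$. Then $E$ has a rational point of order 2, so its reduction at 2 is ordinary.

For $p\mid N$, the smooth locus of $X_0(N)_{\mathbb F_p}$ has two components. They contain the cusps $\infty$ and $0$, both of which map to $0$. The Néron mapping property gives:

$(*)$ *Cusps, and points with ordinary reduction at a place above $p$, map into the identity component of the Néron model at $p$.*

In particular $C$ is cyclic. Let $E'$ be the quotient of $E$ by the subgroup of order 2 in $C$, and let $R'\in E'(\mathbb Q)$ generate the kernel of the dual isogeny. By Tate uniformization, $R'$ lies outside the identity component at every $p\mid N$.

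Suppose that $C$ contains a point of order 4. Its image in $E'$ has order 2 and lies in every identity component, so it differs from $R'$. Write $E'$ as $y^2=x(x-A_1)(x-A_2)$, minimal at odd primes, with this point at $(0,0)$. Then $A_1,A_2\in\mathbb Z[1/2]^\times$, and we may assume $A_1/A_2=\pm2^l$ with $l\ge0$.

Ordinary reduction at 2 requires $\operatorname{ord}j(E')=0$, which forces $l=4$. So $N$ is 15 or 17. At these levels $L(E,1)\ne0$, a contradiction.

Thus $|C|=2$. The composite $\phi':X_0(N)\to E'$ has degree $2\deg\phi$ and satisfies $\phi'\circ w_a=\eta_a\phi'$. We show that its fibre over $R'$, which is $W$-stable, has degree divisible by $2^\omega$.

By $(*)$ the fibre contains no cusp. A fixed point of $w_a$, with $1<a<N$, has complex multiplication by $\mathbb Q(\sqrt{-a})$, and each $p\mid N/a$ splits in this field. It has ordinary reduction there, so $(*)$ excludes it too. Hence each $W$-orbit in the fibre is either free, or has size $2^{\omega-1}$ and consists of fixed points of $w_N$.

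If $\eta_N=1$, these fixed points have even multiplicity, and we are done.

If $\eta_N=-1$, they have odd multiplicity, and all fixed points of $w_N$ map into $E'[2]$. The fixed points form one Galois orbit of discriminant $-4N$ and, if $N\equiv3\pmod4$, a second of discriminant $-N$. Their total number is $h(-4N)$, $4h(-N)$ or $2h(-N)$, according as $N\equiv1\pmod4$, $N\equiv3\pmod8$ or $N\equiv7\pmod8$. By genus theory it is divisible by $2^\omega$. It remains to show that the fibre contains all of these points or none.

Since $R'$ is rational, this is clear when there is one Galois orbit. Otherwise let $z_1$ have discriminant $-N$. Since $a_2(E)$ is odd,
$$\phi'(z_1)=\sum_{z\in T_2z_1}\phi'(z).$$
Squares in $G_{\mathbb Q}$ act trivially on $E'[2]$.

- If $N\equiv3\pmod8$, then $T_2z_1$ consists of three points of discriminant $-4N$, permuted cyclically by a Galois element. They have the same image.
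- If $N\equiv7\pmod8$, then $T_2z_1=z_2+z_1^\sigma+z_1^{\sigma^{-1}}$ for a Galois element $\sigma$, with $z_2$ of discriminant $-4N$. The last two images cancel.

In both cases $\phi'(z_1)=\phi'(z_2)$ for some $z_2$ of discriminant $-4N$, as required. ∎

### Proof of Theorem A

Suppose first that $E(\mathbb Q)[2]=0$. A cubic field has discriminant of absolute value at least 23 and of 2-adic valuation at most 3. So $E[2]$ is ramified at some odd prime. The reduction there is multiplicative, so $\Delta_E$ has odd valuation there. Thus (H) holds, and Theorem B applies.

Suppose now that $E$ has a rational 2-isogeny $\psi:E\to E'$. We recall the standard bound $r\le\omega(N)-1$ (compare [CP]). The groups $E'(\mathbb Q)/\psi E(\mathbb Q)$ and $E(\mathbb Q)/\hat\psi E'(\mathbb Q)$ embed in $\mathbb Q^\times/\mathbb Q^{\times2}$, and the product of their orders is $2^{r+2}$.

At a good prime, both images consist of elements of even valuation. At a bad prime, one of the two isogenies becomes $\mathbb G_m/q^{2\mathbb Z}\to\mathbb G_m/q^{\mathbb Z}$ over the maximal unramified extension, so one image has even valuations. Finally, one of the images consists of positive numbers. Hence $r+2\le\omega(N)+1$.

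If $r=0$ there is nothing to prove. Otherwise $L(E,1)=0$ by Kolyvagin's theorem [Ko], and Theorem C gives $2^r\mid2^{\omega(N)-1}\mid m_E$. ∎
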